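\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\para}{\par\medskip\refstepcounter{thm}\textbf{\thethm.}\ }
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\BZ}{\mathbf Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CY}{\mathcal Y}
\newcommand{\be}{\mathbf e}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\vL}{\varLambda}
\newcommand{\Om}{\Omega}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\Sym}{\operatorname{Sym}}
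\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title[Character tables of finite symplectic groups]
{Generalized Green functions and the character tables\\ of finite symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper treats the problem of writing down the character table of
$Sp_{2n}(\Fq)$. We prove a closed formula for the value of every irreducible
character at every conjugacy class, valid for all $n$ and all $q$.
Like Green's formula for $GL_n(\Fq)$, it expresses the value as the scalar
product of two explicit symmetric functions.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\Fq$ be a finite field of characteristic $p$. By Green [Gr], each entry
of the character table of $GL_n(\Fq)$ is the scalar product of a product of
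Schur functions with a product of Hall--Littlewood functions, see [M, IV].
Ennola duality gives the same for unitary groups. In this paper we prove such
a formula for $Sp_{2n}(\Fq)$, with no condition on $n$, $p$ or $q$
(Theorem 5.2).

For symplectic groups, the theory of character sheaves has provided an
algorithm, and only for some $q$. One first computes the generalized Green
functions by a recursive factorization of matrices [L2]; the scalars left
open in this step were determined by Shoji [S3]. One then needs the matrix
relating character sheaves to irreducible characters. It was found by Shoji
[S1], [S4] for $p=2$, and by Waldspurger [W1] for $p$ and $q$ large enough.
For odd $p$ the center is disconnected, so that [S1] does not apply.
As far as we know, there is no odd $q$ for which the character table was
determined for all $n$, even by an algorithm.

The main ingredient is the multiplication by a Weil character. We identify
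the class functions on all the groups $Sp_{2n}(\Fq)$ with a Fock space, and
show that for odd $q$ this multiplication becomes an explicit vertex
operator. Iterating it, starting from the trivial group, we obtain an
orthonormal basis consisting of virtual characters. The Fourier matrices and
their fourth roots of unity come out of this construction. It uses neither
the classification of character sheaves nor [S1] or [W1]. The case of even
$q$ is then deduced from that of odd $q$ and [S4]. Orthogonal groups are not
treated here.

The vertex operator is found from a closed formula for generalized Green
functions (Theorem 2.3). Hall--Littlewood functions attached to symbols were
introduced by Shoji [S2], [S5]. For odd $p$ and classes whose Jordan blocks
are all even, a formula by raising operators was proved by Waldspurger [W2].
We need all classes and all $p$, and give a direct proof by means of
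operators modelled on those of Jing [J]. The passage to small $q$ in 2.7 uses
restriction of scalars, an idea taken from Digne [D] and Geck [Ge].
Multiplicities in products with a Weil character have been studied, from
another point of view, in the finite Gan--Gross--Prasad problem [Wa].

\section{Hall--Littlewood functions attached to symbols}

\para
We follow [M] for symmetric functions. We use plethystic notation and put
$\Om[X]=\sum_m h_m(X)$. Let $\CS=\Sym(X_+)\otimes\Sym(X_-)$, over
$\mathbf C$, with the bilinear form $\langle\ ,\ \rangle$ for which the
$s_{\al,\beta}=s_\al(X_+)s_\beta(X_-)$ are orthonormal. Signs $\pm$ are
identified with $\pm1$. Put
\[
p_k^\ve(X)=p_k(X_+)+\ve\,p_k(X_-)\qquad(\ve=\pm).
\]
Let $W_m$ be the Weyl group of type $C_m$. If $w\in W_m$ has cycles of
lengths $k_i$ and signs $\ve_i$, put $p_w=\prod p_{k_i}^{\ve_i}$. The
irreducible characters of $W_m$ are
$\chi_{\al,\beta}(w)=\langle s_{\al,\beta},p_w\rangle$.

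Fix $0<t<1$. Put $\wt f=f[X_+-tX_-,\,X_--tX_+]$ and
$(f,g)_t=\langle\wt f,g\rangle$. The substitution multiplies $p_k^\ve$ by
$1-\ve t^k$, so $(\ ,\ )_t$ is positive definite on real functions. Define
operators $H_m^\ve$ by
\begin{equation*}\tag{1.1.1}
H^\ve(z)f=\sum_{m\in\BZ}z^mH^\ve_mf
 =\Om[zX_\ve]\,f[X_\ve-1/z,\ X_{-\ve}+t/z].
\end{equation*}
The product $H^\ve(z)H^{\ve'}(w)$ is the normally ordered product (all
substitutions are made before the multiplications) times $1-w/z$ if
$\ve=\ve'$, and times $(1-tw/z)^{-1}$ if $\ve\ne\ve'$. It follows that
$H^\ve_{m-1}H^\ve_m=0$, and that
\begin{equation*}\tag{1.1.2}
H^+_aH^-_b+tH^-_{b+1}H^+_{a-1}=H^-_bH^+_a+tH^+_{a+1}H^-_{b-1}.
\end{equation*}
In fact, both sides are the coefficient of $z^aw^b$ in the normally ordered
product of $H^+(z)$, $H^-(w)$ times $\sum_{k\in\BZ}t^{|k|}(w/z)^k$.
We denote this operator by $T_{a,b}$.

\para
Let $r\ge2$ be an even integer. A \emph{$u$-symbol} is a pair
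$\vL=(\vL_+,\vL_-)$ of finite sets (the rows) of the form
\[
\vL_+=\{\al_i+r(N_+-i)\}_{1\le i\le N_+},\qquad
\vL_-=\{\beta_i+r(N_--i)+r/2\}_{1\le i\le N_-},
\]
where $\al,\beta$ are partitions. We call $\al_i$ or $\beta_i$ the
\emph{part} of the corresponding entry, and $d=N_+-N_-$ the \emph{defect}.
We put $s_\vL=s_{\al,\beta}$. Two $u$-symbols with the same $(\al,\beta,d)$
are said to differ by a shift, and are identified. Let $c_1\ge\dots\ge c_N$
be all the entries, and let $\ve_i$, $\mu_i$ be the row and the part of
$c_i$. Two $u$-symbols are \emph{similar} if they have the same sequence
$(c_i)$ after a shift. Put
\[
b(\vL)=\sum_i(i-1)\bigl(c_i-r(N-i)/2\bigr).
\]

We define $Q_\vL=H^{\ve_1}_{\mu_1}\cdots H^{\ve_N}_{\mu_N}\cdot1$, except
that the two factors for a pair of equal entries, with parts $a$ in $\vL_+$
and $b$ in $\vL_-$, are replaced by $T_{a,b}$. This does not depend on the
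shift. Explicitly,
\begin{equation*}\tag{1.2.1}
Q_\vL=\text{coefficient of }z_1^{\mu_1}\cdots z_N^{\mu_N}\text{ in }
\prod_i\Om[z_iX_{\ve_i}]\prod_{i<j}k_{ij},
\end{equation*}
where
\[
k_{ij}=\begin{cases}
1-z_j/z_i&\text{if }\ve_i=\ve_j,\\
\sum_{k\ge0}t^k(z_j/z_i)^k&\text{if }\ve_i\ne\ve_j,\ c_i>c_j,\\
\sum_{k\in\BZ}t^{|k|}(z_j/z_i)^k&\text{if }c_i=c_j.
\end{cases}
\]

\begin{prop}
Let $\CS_{<\vL}$ be the span of the $s_M$, where $M$ has the same defect as
$\vL$, $\deg s_M=\deg s_\vL$, and $b(M)<b(\vL)$. Then $Q_\vL$ is the unique
element of $s_\vL+\CS_{<\vL}$ orthogonal to $\CS_{<\vL}$ for $(\ ,\ )_t$.
\end{prop}

\begin{proof}
Uniqueness is clear. Let $\Sigma_j(\vL)=c_1+\dots+c_j$. Expand each $T_{a,b}$
by the left side of (1.1.2). Then $Q_\vL$ is a combination of products of two
Jacobi--Trudi determinants, whose indices are obtained from $(\mu_i)$ by
raising operators, for some ordering of the equal entries. The term without
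raising operator is $s_\vL$. Any other nonzero term is a multiple of some
$s_M$. Straightening a determinant does not decrease the sum of its first $k$
indices. Hence $\Sigma_j(M)\ge\Sigma_j(\vL)$ for all $j$, with strict
inequality for some $j$. This gives $b(M)<b(\vL)$, and so
$Q_\vL\in s_\vL+\CS_{<\vL}$.

For the orthogonality, it is enough to show that
\begin{equation*}\tag{1.3.1}
\Sigma_j(M)\le\Sigma_j(\vL)\quad\text{for all $j$, if $s_M$ occurs in }\wt Q_\vL.
\end{equation*}
Here we continue both rows indefinitely downwards, using zero parts.
Under $f\mapsto\wt f$, the operator $H^\ve_m$ becomes
\[
\wt H^\ve_m=\sum_{i\ge0}(-t)^ie_i(X_{-\ve})B^\ve_{m-i},
\]
where $B^\ve_m$ is the Bernstein operator $s_\al\mapsto s_{(m,\al)}$ in the
alphabet $X_\ve$. Let $w_{k,l}(f)$ be the maximum of
$\al_1+\dots+\al_k+\beta_1+\dots+\beta_l$ over the $s_{\al,\beta}$ occurring
in $f$; it is $-\infty$ if $k<0$ or $l<0$. After straightening
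$s_{(m-i,\al)}$, the sum of the first $k$ parts is
$m-i+\al_1+\dots+\al_{k-1}$ or $\al_1+\dots+\al_k-k$. Multiplication by $e_i$
adds at most $\min(i,l)$ to $\beta_1+\dots+\beta_l$. Thus
\begin{equation*}\tag{1.3.2}
w_{k,l}(\wt H_m^+f)\le\max\bigl(m+w_{k-1,l}(f),\ w_{k,l}(f)-k+l\bigr),
\end{equation*}
and symmetrically for $\wt H^-_m$. Next we claim that $w_{k,l}(\wt T_{a,b}f)$
is at most the largest of
\begin{align*}
m_{11}&=a+b+w_{k-1,l-1}(f),& m_{10}&=a+w_{k-1,l}(f)+k-1-l,\\
m_{00}&=w_{k,l}(f),& m_{01}&=b+w_{k,l-1}(f)+l-1-k.
\end{align*}
We may assume that $f=s_{\al,\beta}$. By (1.3.2), the left side of (1.1.2)
gives this bound with $m_{01}+1$ in place of $m_{01}$, and the right side
gives it with $m_{10}+1$ in place of $m_{10}$. If $k=0$ or $l=0$, one of
$m_{10},m_{01}$ is $-\infty$. Otherwise $m_{10}+m_{01}=m_{11}+m_{00}-2$, so
that $\min(m_{10},m_{01})+1\le\max(m_{11},m_{00})$. The claim follows.

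Let $I$ be a finite set of entries of the continued symbol $\vL$. An
\emph{inversion} of $I$ is a pair of entries $x>y$ with $x\notin I$,
$y\in I$. Let $\varphi(I)$ be the sum of the entries in $I$, plus $r-1$ for
each inversion within a row, plus $1$ for each inversion between the two
rows. We iterate the above bounds, letting $I$ record the entries for which
the part $m$, $a$ or $b$ is used. Since adding an entry to a row increases
$N_\pm$ by $1$, we find that the sum of the $k$ largest entries of $M_+$ and
the $l$ largest entries of $M_-$ is at most $\varphi(I)$, for some $I$ with
$|I|=k+l$. So (1.3.1) will follow from $\varphi(I)\le\Sigma_{|I|}(\vL)$.
To prove this we move $I$ upwards, without decreasing $\varphi$, until it has
no inversion.

Suppose that $x>y$ is an inversion formed by neighbours in one row, and
replace $y$ by $x$ in $I$. Then $\varphi$ changes by $x-y-(r-1)-g$, where $g$
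counts the entries of the other row which are in $I$ and in $[y,x)$, or not
in $I$ and in $(y,x]$. We have $x-y\ge r$ and $x-y\ge(g-1)r$, and the second
inequality is strict unless the other row has counted entries at both $x$ and
$y$. So the change is $\ge0$, except when $g=2$, $x-y=r$ and the other row has
the same inversion $x>y$. In that case we move both entries, and $\varphi$ is
unchanged.

Suppose now that there is no inversion within a row. If an inversion remains,
let $x$ be the largest entry outside $I$ in one row and $y<x$ the smallest
entry of $I$ in the other row. Replace $y$ by $x$. We lose $g_1+g_2-1$
inversions, where $g_1$ is the number of entries of the row of $y$ in
$[y,x)$, and $g_2$ that of the row of $x$ in $(y,x]$. Since
$x-y\ge(g_i-1)r+1$ for $i=1,2$, we have $x-y\ge g_1+g_2-1$. This proves the
proposition.
\end{proof}

\section{Generalized Green functions}

\para
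Let $G_n=Sp_{2n}$, with Frobenius map $F$ over $\Fq$ and symplectic form
$[\ ,\ ]$. From now on $t=q^{-1}$, $r=2$ if $p\ne2$, and $r=4$ if $p=2$. Put
$n_d=rd(d-1)/4$.

We recall the generalized Springer correspondence ([L1], [LS]; see
[S3, \S3]). The pairs $(C,\CE)$, with $C$ a unipotent class of $G_n$ and
$\CE$ an equivariant simple local system on $C$, are in bijection with the
$u$-symbols $\vL$ of odd defect $d$ such that $n_d+|\al|+|\beta|=n$. We write
them as $(C_\vL,\CE_\vL)$. The class $C_\vL$ corresponds to the similarity
class of $\vL$, and $b(\vL)$ is the dimension of the variety of Borel
subgroups containing an element of $C_\vL$ [LS, \S4]. The trivial local system
corresponds to the symbol with $\ve_i=(-1)^{i-1}$. The other symbols are
obtained from it by exchanging the rows in some intervals, and $\CE_\vL$ is
the character of the component group which is $-1$ exactly on the generators
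attached to these intervals. The series of $\vL$ is determined by $d$. Its
cuspidal pair is given by $\al=\beta=\emptyset$, and has Jordan blocks
$r,2r,\dots,kr$, where $k=d-1$ if $d>0$ and $k=-d$ if $d<0$.

In [S3, \S2] a \emph{split} element is defined in each $C^F$. Let $\psi_\vL$
be the characteristic function of $\CE_\vL$ with value $1$ at the split
element, extended by zero. Its values on $C_\vL^F$ are $\pm1$.

For $p\ne2$ we need these data explicitly. Let $\eta$ be the quadratic
character of $\Fq^*$, and put $\ka=\eta(-1)$. Let $u\in G_n^F$ be unipotent,
with Jordan blocks $\la_1\ge\dots\ge\la_l>0$, and put $J=(u-1)(u+1)^{-1}$.
Then $u$ is an orthogonal sum of even blocks and of pairs of equal odd
blocks. For an even block $\la_i$ with cyclic vector $v$, put
\begin{equation*}\tag{2.1.1}
a_i=\eta\bigl((-1)^{\la_i/2+i}\,[v,J^{\la_i-1}v]\bigr).
\end{equation*}
The split element is the one with all $a_i=1$. (In [S3, (2.9.1)] the parts
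are numbered increasingly. One has to complete $\la$ by zeros to an even
length, as in [S3, 3.6(a)], so that removing a block of size $2$ in
[S3, 4.9(i)] does not renumber the others.) Take $N=l$ if $l$ is odd, and
$N=l+1$, $\la_N=0$ if $l$ is even. The entries of the symbols of $u$ are
\[
c_i=\la_i/2+N-i\quad(\la_i\text{ even}),\qquad
c_i=c_{i+1}=(\la_i-1)/2+N-i\quad(\text{odd pair}).
\]
They may be placed in the rows in any way which gives a $u$-symbol, and
$\psi_\vL(u)$ is the product of the $a_i$ over the even blocks with
$\ve_i\ne(-1)^{i-1}$.

\para
Let $\CC$ be the direct sum over $n\ge0$ of the spaces of class functions on
$G_n^F$, with the usual inner product $(\ ,\ )$. For $k\ge1$ and $\ve=\pm$,
let
\[
T_k^\ve=\{x\in\ol{\mathbf F}_q^{\,*}\mid x^{q^k}=x^\ve\}.
\]
This is the group of rational points of the maximal torus of $G_k$ attached
to a $k$-cycle of sign $\ve$. For a function $\theta$ on $T=T_k^\ve$, let
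$R_T(\theta)$ be the operator on $\CC$ which sends $f$ to the Lusztig
induction of $\theta\otimes f$ from $T\times G_n^F$ to $G_{n+k}^F$. By the
Mackey formula [BM], it does not depend on a parabolic subgroup. We denote by
$1_x$ the characteristic function of $x\in T$.

For odd $d$, let $\gamma_d=q^{b(\vL)+n_d/2}\psi_\vL$, where $\vL$ is the
cuspidal symbol of defect $d$. This function on $G_{n_d}^F$ has norm $1$,
since its class is distinguished. For $w\in W_m$ with cycles $(k_i,\ve_i)$,
put
\[
\CG_{d,w}=\Bigl(\prod_iR_{T_{k_i}^{\ve_i}}(1_1)\Bigr)\gamma_d .
\]
This function is supported on the unipotent elements.

Let $\CF=\bigoplus_{d\in\BZ}\CS\be_d$, with $\deg\be_d=n_d$, and let
$\CF_{\rm odd}$ be the sum over odd $d$. We extend $\langle\ ,\ \rangle$ to
$\CF$ by making the $\be_d$ orthonormal. For a unipotent element
$u\in G_n^F$, define
\begin{equation*}\tag{2.2.1}
\Gamma(u)=\sum_{\vL}q^{\,b(\vL)+n_d/2}\,\psi_\vL(u)\,Q_\vL\,\be_d\ \in\CF_{\rm odd},
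\end{equation*}
where $\vL$ runs over the symbols of the class of $u$, and $d$ is the defect
of $\vL$.

\begin{thm}
For all $q$, we have $\CG_{d,w}(u)=\langle p_w\be_d,\Gamma(u)\rangle$. The
$\CG_{d,w}$, with $w$ taken up to conjugacy, form an orthogonal basis of the
unipotently supported functions, and
$(\CG_{d,w},\CG_{d,w})=|Z_{W_m}(w)|/\prod_i|T_{k_i}^{\ve_i}|$.
\end{thm}

\para
The proof occupies the rest of this section. Fix $d$ and $m=n-n_d$, and let
$(C_0,\CE_0)$ be the cuspidal pair of $G_{n_d}$. Let $\CY\subset G_n$ be the
set of conjugates of the elements $(x_1,\dots,x_m,v)\in GL_1^m\times C_0$ such
that the $x_i^{\pm1}$ are all distinct. Ordering these eigenvalues gives a
covering of $\CY$ with group $W_m$, hence a local system $\CL_\chi$ for each
irreducible character $\chi$ of $W_m$. Applying $\CE_0$ to the restriction of
$g\in\CY$ to its generalized $1$-eigenspace gives a local system $\CE$ of rank
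one on $\CY$. We give it the Frobenius structure defined by $\gamma_d$. Put
$K_\chi=\IC(\ol\CY,\CE\otimes\CL_\chi)$, without shift, and let $f_\chi$ be
its characteristic function on the unipotent elements. Then
\[
\CG'_{d,w}=\sum_\chi\chi(w)f_\chi
\]
is the generalized Green function attached to $1\otimes\gamma_d$ on the Levi
subgroup of type $w$. These functions satisfy the orthogonality relations
stated in Theorem 2.3 [L2, 9.11, 10.9]. By Lusztig [L3, 1.14],
\begin{equation*}\tag{2.4.1}
\CG_{d,w}=\CG'_{d,w}\quad\text{if $q$ is large with respect to $n$.}
\end{equation*}

The action of $W_m$ used in [L1] differs from the present one by a linear
character (cf.\ [B]). The next lemma takes care of this.

\begin{lem}
Let $\chi=\chi_{\al,\beta}$, and let $\vL$ be the $u$-symbol of defect $d$
with partitions $(\al,\beta)$. The restriction of $K_\chi$ to the unipotent
variety is a shift of $\IC(\ol C_\vL,\CE_\vL)$.
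\end{lem}

\begin{proof}
Let $\xi=\chi_{\emptyset,(m)}$, so that $\xi\chi_{\al,\beta}=\chi_{\beta,\al}$.
Put $e=0$ if $d>0$ and $e=1$ if $d<0$. In [L1, 9.2, 9.5] the action is
normalized so that the unit character corresponds to the dense unipotent class
$C_1$ in $\ol\CY$. The only symbol of defect $d$ for $C_1$ is obtained from
the cuspidal symbol by adding $m$ to its largest entry, which lies in the row
$(-1)^e$. Accordingly, the character attached to $\vL$ in this normalization
is $\xi^e\chi_{\al,\beta}$. So we have to show that $K_{\xi^e}$ is nonzero on
$C_1$. For this it suffices to extend $\CE\otimes\CL_{\xi^e}$ to a local
system on an open subset of $\ol\CY$ containing $C_1$.

This is trivial for $d=1$. Otherwise, let $2h$ be the largest block of $C_0$.
In $C_1$ it is replaced by $2h+2m$. The system $\CE_0$ is a tensor product of
some of the systems $\CE^{(j)}$ attached to the blocks $2j$ of $C_0$, and by
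2.1, $\CE^{(h)}$ occurs exactly when $e=1$. It is therefore enough to extend
$\CE^{(j)}$ for $j<h$, and $\CE^{(h)}\otimes\CL_\xi$. Note that symmetric
functions of the $x_i+x_i^{-1}$ are regular on $\ol\CY$.

Assume that $p\ne2$. We work where $-1$ is not an eigenvalue, and put
$J=(g-1)(g+1)^{-1}$, $y_i=(x_i-1)/(x_i+1)$, $P=\prod_i(J^2-y_i^2)$. The open
set where $J,\dots,J^{2h-1}$ and $J^{2h-1}P$ have their generic ranks contains
$C_1$. On it we have the line bundles
\[
\Ker J^{2j}/(\Ker J^{2j-1}+J\Ker J^{2j+1})\quad(j<h),\qquad
V/\Ker(J^{2h-1}P),
\]
where $V$ is the natural module. They carry the nondegenerate forms
$[v,J^{2j-1}v]$ and $[v,J^{2h-1}Pv]$, whose vectors of norm $1$ form double
coverings. The first ones extend the $\CE^{(j)}$. On $\CY$, the last form is
$\prod(-y_i^2)$ times the form defining $\CE^{(h)}$. Since $\prod y_i$
transforms by $\xi$, its covering extends $\CE^{(h)}\otimes\CL_\xi$.

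Assume that $p=2$. Put $J=g+g^{-1}$, $z_i=x_i+x_i^{-1}$ and
$P=\prod_i(J-z_i)$. On the open set where $J,\dots,J^{h-1}$ and $J^{h-1}P$
have their generic ranks we have the plane bundles
\[
\Ker J^{j}/(\Ker J^{j-1}+J\Ker J^{j+1})\quad(j<h),\qquad V/\Ker(J^{h-1}P),
\]
with the nondegenerate quadratic forms $[gJ^{j-2}v,v]$ and $[gJ^{h-2}Pv,v]$.
These forms are well defined on $\CY$, because the blocks of $C_0$ differ by
at least $4$, and hence on the whole open set. Their singular lines form
double coverings. The generator attached to the block $2j$ acts as $g$ on that
block and trivially on the others [S3, 2.7], so it is a reflection in the
$j$-th plane. Hence the first coverings extend the $\CE^{(j)}$. On $\CY$, the
last form is proportional to
\[
[gJ^{h-2}v,v]+c\,[gJ^{h-1}v,v],\qquad c=\textstyle\sum_iz_i^{-1}.
\]
Computing in a basis $v,(g-1)v$, we see that the second term adds $c$ to the
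Arf invariant. Now $c=y^2+y$ with $y=\sum_i(1+x_i)^{-1}$, and
$x_i\mapsto x_i^{-1}$ replaces $y$ by $y+1$. So the last covering again
extends $\CE^{(h)}\otimes\CL_\xi$.
\end{proof}

\para
Write $f_\vL$ for $f_\chi$ in the situation of Lemma 2.5. It vanishes outside
$\ol C_\vL$. Shoji's theorem [S3, Theorem 4.2] states that it is equal to
$q^{b(\vL)+n_d/2}\psi_\vL$ on $C_\vL^F$. By [L2, 24.4] we can write
\[
f_M=\sum_\vL q^{\,b(\vL)+n_d/2}\,K_{M\vL}\,\psi_\vL,
\]
where $\vL$ runs over the symbols of defect $d$ and the $K_{M\vL}$ are
rational. Put $Q'_\vL=\sum_MK_{M\vL}s_M$. Then $Q'_\vL\in s_\vL+\CS_{<\vL}$.

We have $\prod|T_{k_i}^{\ve_i}|=q^m\prod(1-\ve_it^{k_i})$. So by the
orthogonality relations, the Gram matrix of the $f_M$ is $q^{-m}$ times the
inverse of the matrix $((s_M,s_{M'})_t)$. Since $\psi_\vL$ and $\psi_M$ are
orthogonal for $b(\vL)\ne b(M)$, it follows that $(Q'_\vL,Q'_M)_t=0$ in that
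case. Thus $Q'_\vL$ is orthogonal to $\CS_{<\vL}$, and $Q'_\vL=Q_\vL$ by
Proposition 1.3. We have proved, for all $q$, that the $\CG'_{d,w}$ form a
basis and that
\begin{equation*}\tag{2.6.1}
\CG'_{d,w}(u)=\langle p_w\be_d,\Gamma(u)\rangle.
\end{equation*}

\para
It remains to remove the condition in (2.4.1). Let $G=G_n$, let $L$ be the
Levi subgroup of type $w$, and let $LU$ be a parabolic subgroup. For unipotent
$u\in G^F$, $v\in L^F$, let $t_F(u,v)\in\BZ$ be the Lefschetz number of
$(u,v)$ on the variety $\{gU\mid g^{-1}F(g)\in UF(U)\}$. We show that, for a
prime $\pi\ne p$,
\begin{equation*}\tag{2.7.1}
t_{F^\pi}(u,v)\equiv t_F(u,v)\pmod\pi.
\end{equation*}
Consider $G^\pi$ with the Frobenius map
$F'(g_1,\dots,g_\pi)=(Fg_\pi,Fg_1,\dots,Fg_{\pi-1})$. Its group of rational
points is $G^{F^\pi}$. The variety attached to
$U\times FU\times\dots\times F^{\pi-1}U$ is the one for $(G,F^\pi)$. By [BM],
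we get the same Lefschetz numbers from the variety attached to $U^\pi$. On
the latter the cyclic permutation $\zeta$ of the factors acts. It commutes
with $(u,v)$, and its fixed point set is the variety for $(G,F)$. By
[DL, 3.2], the Lefschetz number of $(u,v)\zeta$ is $t_F(u,v)$. As $\zeta$ has
order $\pi$, (2.7.1) follows.

Now
\[
\CG_{d,w}(u)=\sum_vt_F(u,v^{-1})\,\gamma_d(v)\,|Z_L(v)^F|^{-1},
\]
where $v$ runs over representatives of the rational classes in $C_0$. Let
$\pi$ be a large prime, and replace $F$ by $F^\pi$. Then $L$ is still of type
$w$, the same elements $v$ represent the rational classes, and the signs
$\psi_\vL(u)$, $\psi_\vL(v)$ are unchanged. After multiplication by
$q^{n_d/2}$, the coefficients $\gamma_d(v)|Z_L(v)^F|^{-1}$ and the right side
of (2.6.1) are given by fixed rational functions of $q$. The equality (2.4.1)
holds for $q^\pi$, and $q^\pi\equiv q\pmod\pi$. By (2.7.1), the rational
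numbers $q^{n_d/2}\CG_{d,w}(u)$ and $q^{n_d/2}\CG'_{d,w}(u)$ are congruent
modulo $\pi$. Since $\pi$ is arbitrarily large, they are equal. Theorem 2.3
is proved.

\section{The characteristic map}

\para
For $x\in\ol{\mathbf F}_q^{\,*}$, $x\ne\pm1$, the orbit $o=\{x^{\pm q^i}\}$
has an even number $2e$ of elements, and $x\in T_e^\ve$ for a unique sign
$\ve$. We write $e=e(o)$, $\ve=\ve(o)$, and attach an alphabet $X_o$ to $o$.
For odd $q$ put
\[
\CM=\CF_{\rm odd}\otimes\CF_{\rm odd}\otimes\bigotimes_o\Sym(X_o).
\]
The alphabets in the second factor are denoted by $X'_\pm$, and we write
$\be_{d,d'}=\be_d\otimes\be_{d'}$. For even $q$ the second factor is omitted,
as is everything below which refers to it. We denote by $\langle\ ,\ \rangle$
the product of the bilinear forms on the factors.

Let $g=su\in G_n^F$. The centralizer of $s$ is the product of the symplectic
groups of its eigenspaces for $\pm1$ and of groups $GL_m(q^{e(o)})$ or
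$U_m(q^{e(o)})$, according as $\ve(o)=+$ or $-$. Let $u_1,u_{-1}$ be the
components of $u$ in the first two factors, and $\la(o)$ its Jordan type in
the factor $o$. Define
\begin{equation*}\tag{3.1.1}
\Gamma(g)=\Gamma(u_1)\otimes\Gamma(u_{-1})\otimes\bigotimes_o
\wt H_{\la(o)}\bigl(X_o;\ \ve(o)q^{e(o)}\bigr)\ \in\CM.
\end{equation*}
Here $\wt H_\la(X;z)=z^{b(\la)}\sum_\mu K_{\mu\la}(z^{-1})s_\mu(X)$, with
$K_{\mu\la}$ the Kostka polynomial and $b(\la)=\sum(i-1)\la_i$. The
\emph{characteristic map} $\Phi:\CM\to\CC$ is defined by
\[
\Phi(f)(g)=\langle f,\Gamma(g)\rangle.
\]

For $x\in T=T_k^\ve$, put $p_T[x]=p_k^\ve(X)$ if $x=1$,
$p_T[x]=p_k^\ve(X')$ if $x=-1\ne1$, and $p_T[x]=p_{k/e(o)}(X_o)$ if $x$ lies
in the orbit $o$. For a function $\theta$ on $T$, put
\[
p_T(\theta)=\sum_{x\in T}\theta(x)\,p_T[x].
\]
The centralizer $W_T$ of the $k$-cycle in $W_k$ has order $2k$, and acts on
$T$ by the maps $x\mapsto x^{\pm q^i}$.

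\begin{prop}
The map $\Phi$ is bijective, and
$\Phi(p_T(\theta)f)=R_T(\theta)\Phi(f)$. Identify $\CM$ with $\CC$ by $\Phi$.
Then the $\be_{d,d'}$ are orthonormal and are killed by all the adjoint
operators $p_T(\theta)^*$. For irreducible characters $\theta,\theta'$ of
$T,T'$ we have
\[
[\,p_T(\theta)^*,\,p_{T'}(\theta')\,]=
\de_{T,T'}\,\#\{w\in W_T\mid w\theta=\theta'\}.
\]
\end{prop}

\begin{proof}
Centralizers of semisimple elements are connected. So $\CC$ is, as a Hilbert
space, the tensor product over $1$, $-1$ and the orbits $o$ of the spaces of
unipotently supported functions on the corresponding series of groups. By the
character formula for Lusztig induction [DM], the operator $R_T(1_x)$ acts only
on the factor attached to $x$, as the Lusztig induction of $1_1$ from $T$ in
that series. For $x=\pm1$ we apply Theorem 2.3. For $x\in o$, the torus $T$ is
of Coxeter type in a general linear or unitary group of degree $k/e(o)$, and
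the Green functions are $\langle p_\mu,\wt H_\la\rangle$ by [M, III.7] and
[K]. This proves the first sentence. The orthogonality relations for these
functions say that $p_T[x]^*$ is a derivation, and that
\[
[\,p_T[x]^*,\,p_{T'}[x']\,]=\de_{T,T'}\,|T|^{-1}\#\{w\in W_T\mid wx=x'\}.
\]
The remaining assertions follow.
\end{proof}

\para
We introduce new alphabets. For odd $q$, let $\eta_T$ be the character of
order $2$ of $T$. Define $Y_\pm$ and $Y'_\pm$ by
\begin{equation*}\tag{3.3.1}
p_k^\ve(Y)=p_T(1),\qquad p_k^\ve(Y')=p_T(\eta_T)\qquad(T=T_k^\ve).
\end{equation*}
Let $\Theta$ be a set of representatives of the $W_T$-orbits of characters
with trivial stabilizer, for all $T$. For a character $\theta\in\Theta$ of
$T_e^\ve$, put $e(\theta)=e$, $\ve(\theta)=\ve$, and define $Y_\theta$ by
\begin{equation*}\tag{3.3.2}
p_m(Y_\theta)=p_T(\theta\circ\det),\qquad T=T_{em}^{\ve^m},\quad
\det x=x^{1+\ve q^e+\dots+(\ve q^e)^{m-1}}.
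\end{equation*}
Each $W_T$-orbit of irreducible characters of each $T$ appears exactly once in
(3.3.1) and (3.3.2). Hence by Proposition 3.2,

\medskip\noindent
(3.3.3)\ \ the products of Schur functions in $Y_\pm$, $Y'_\pm$, $Y_\theta$
with the $\be_{d,d'}$ form an orthonormal basis of $\CC$.
\medskip

Let $\CQ\subset\CC$ be the span of those basis elements which involve no
$Y_\theta$.

\section{Multiplication by Weil characters}

\para
In this section $q$ is odd. Let $\omega$ be the Weil character attached to a
fixed additive character of $\Fq$, on all the $G_n^F$. We use the following
facts [G\'e]. The function $\omega$ is multiplicative on orthogonal sums. If
$g=su$ has no eigenvalue $1$, then $\omega(g)=\omega(s)$. For $x\ne1$ in
$T=T_k^\ve$ we have $\omega(x)=\ve\,\eta_T(x)$, which is $\ka^k$ for $x=-1$.

On unipotent elements we compute in the Schr\"odinger model. A pair of odd
blocks gives the value $q$. For a block $\la_i=2j$ with cyclic vector $v$, use
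the Lagrangian $J^jV$. The trace is a sum over the line spanned by $J^{j-1}v$,
and it is equal to $\mathfrak g\,\eta((-1)^j[v,J^{2j-1}v])=\mathfrak g\,\ka^ia_i$.
Here $\mathfrak g$ is a Gauss sum independent of the block, with
$\mathfrak g^2=\ka q$. Put $\iota=\sqrt q/\mathfrak g$, so that $\iota^2=\ka$.
If $u$ has $l$ blocks of which $k$ are even, then the indices of the even
blocks are congruent to $1,\dots,k$ modulo $2$, and $k\equiv l\pmod2$. Thus
\begin{equation*}\tag{4.1.1}
\omega(u)=\iota^{k^2}q^{l/2}\prod a_i,\qquad
\iota^{k^2}=\begin{cases}1&\text{if $l$ is even,}\\ \iota&\text{if $l$ is odd.}\end{cases}
\end{equation*}
For the other Weil character, $\iota$ is replaced by $-\iota$. We denote the
two by $\omega_+=\omega$ and $\omega_-$, and put $\iota_{a,+}=1$,
$\iota_{a,-}=a\iota$ for $a=\pm$.

Let $\sigma$ be the involution of $\CF$ which exchanges $X_+$ with $X_-$ and
$\be_d$ with $\be_{1-d}$. For $\de=\pm$, let $V_\de$ be the constant term in
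$w$ of the operator
\[
V_\de(w)(f\be_d)=(-w)^{n_{d-\de}-n_d}\;\Om[-wX_\de]\;
f[X_\de+1/w,\ X_{-\de}-q/w]\;\be_{d-\de}.
\]

\begin{lem}
For any unipotent element $u$ we have
\[
\sigma\sum_\de\iota_{a,\de}V_\de\,\Gamma(u)=\omega_a(u)\,\Gamma(u).
\]
\end{lem}

\begin{proof}
Define operators $A^\ve_m$ on $\CF$ by
\[
A^\ve(z)(f\be_d)=\sum_mz^mA_m^\ve(f\be_d)
=(\sqrt q\,z)^{n_{d+\ve}-n_d}\,\bigl(H^\ve(z)f\bigr)\be_{d+\ve}.
\]
Suppose that the entry $c_i$ of an even block $\la_i=2m$ is placed in the row
$\ve$, and that the smaller entries form a symbol of defect $d$. By 2.1 its
part is $m-n_{d+\ve}+n_d$. Similarly, for a pair of blocks $2m+1$ the parts
are $m+1-d$ in $\vL_+$ and $m+d$ in $\vL_-$. A placement of the entries which
is not a $u$-symbol contributes zero, since $H^\ve_{m-1}H^\ve_m=0$. Hence
$\Gamma(u)$ is $q^{b(\vL)}$ times the product, in decreasing order of the
blocks, of the operators
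\[
A_m^{\ve}+a_iA_m^{-\ve}\quad(\la_i=2m,\ \ve=(-1)^{i-1}),\qquad
P_m=A^+_mA^-_{m+1}+tA^-_{m+1}A^+_m\quad(\la_i=\la_{i+1}=2m+1),
\]
applied to $\be_1$ if $l$ is even and to $\be_0$ if $l$ is odd.

We commute $V_\de(w)$ with $A^\ve(z)$. Let $\mathcal Z$ be their normally ordered
product, with the scalar factors which occur in $A^\ve(z)V_\de(w)$. The scalar
factors in the opposite order are these times $(-w/\sqrt q\,z)^{-\de\ve}$.
For $\ve=-\de$ we get
\[
V_\de(w)A^\ve(z)=-\frac{w}{\sqrt q\,z}\Bigl(1-\frac{qz}w\Bigr)\mathcal Z
=\sqrt q\Bigl(1-\frac{tw}z\Bigr)\mathcal Z=\sqrt q\,A^\ve(z)V_\de(w).
\]
For $\ve=\de$ we get
\[
V_\de(w)A^\de(z)-\sqrt q\,A^\de(z)V_\de(w)
=-\sqrt q\sum_{k\in\BZ}(w/z)^k\,\mathcal Z .
\]
The constant term in $w$ of the right side is $-\sqrt q\,\mathcal Z|_{w=z}$.
It sends $f\be_d$ to
\[
k_\de(d)\,f[X_\de,\ X_{-\de}+(t-q)/z]\,\be_d,\qquad
k_\de(d)=-\sqrt q\,(-\sqrt q)^{\,n_d-n_{d-\de}}.
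\]
No positive power of $z$ occurs. Therefore $V_\de A^\ve_m=\sqrt q\,A^\ve_mV_\de$
for $m>0$, and also for $m=0$, $\ve=-\de$, while
$V_\de A_0^\de-\sqrt q\,A_0^\de V_\de$ is the scalar $k_\de(d)$ on $\CS\be_d$.
It follows that $V_\de P_m=qP_mV_\de$ for all $m\ge0$. Indeed, in the only
case which is not immediate, $V_+P_0-qP_0V_+$ is $A_1^-$ times
$k_+(d-1)+t\sqrt q\,k_+(d)=0$.

Moreover $V_+\be_1=\be_0$, $V_-\be_0=\be_1$ and $V_+\be_0=V_-\be_1=0$.
Finally $\sigma A^\ve_m=A_m^{-\ve}\sigma$. So conjugation by $\sigma$
multiplies the operator of an even block by $a_i$, and it fixes $P_m$ by
(1.1.2). The lemma now follows from (4.1.1).
\end{proof}

\para
Let $\tau$ be the map which exchanges $Y_\de$ with $Y'_{-\de}$ for $\de=\pm$,
and sends $\be_{d,d'}$ to $\ka^{n_{d'}}\be_{1-d,d'}$. For a symmetric function
$f$ in $Y_\pm,Y'_\pm$ and any $d$, put
\[
U_\de(w)(f\be_{d,d'})=(-w)^{n_{d+\de}-n_d}\;\Om[-w(Y_{-\de}+Y'_{-\de})]\;
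f[Y_\de-1/w,\ Y'_\de-1/w]\;\be_{d+\de,d'},
\]
the alphabets $Y_{-\de},Y'_{-\de}$ in $f$ being unchanged. Then
$U^a(w)=\sum_\de\iota_{a,\de}U_\de(w)\tau$ acts on $\CQ$.

\begin{prop}
For $f\in\CQ$, the orthogonal projection of $\omega_af$ on $\CQ$ is the
constant term of $U^a(w)f$.
\end{prop}

\begin{proof}
By Lemma 4.2, multiplication by $\omega_a$ acts on the first factor of $\CM$
as $\sum_\de\iota_{a,\de}\,{}^tV_\de\,\sigma$. The transpose ${}^tV_\de$ is the
constant term of
\[
f\be_d\mapsto(-w)^{n_{d+\de}-n_d}\,\Om[w(X_\de-qX_{-\de})]\,
f[X_\de-1/w,\ X_{-\de}]\,\be_{d+\de}.
\]
On the other factors it multiplies $p_T[x]$ by $\ve\eta_T(x)$ and $\be_{d'}$ by
$\ka^{n_{d'}}$, by 4.1. Since $\sigma p_T[1]=\ve p_T[1]$, these two maps
together with $\sigma$ send $p_T(\theta)$ to $\ve p_T(\theta\eta_T)$. On $\CQ$
this is $\tau$.

The substitution $X_\de\mapsto X_\de-1/w$ changes $p_T[1]$ by a scalar, and
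changes $p_T(1)$ and $p_T(\eta_T)$ by the same scalar. So it subtracts $1/w$
from $Y_\de$ and from $Y'_\de$. Next, with $T^\pm=T_k^\pm$, we have
\[
p_k(X_\de)-q^kp_k(X_{-\de})
=-\tfrac12|T^+|\,p_{T^+}[1]+\tfrac\de2|T^-|\,p_{T^-}[1],
\]
and $|T|\,p_T[1]$ is the sum of the $p_T(\theta)$ over all irreducible
$\theta$. The projection on $\CQ$ keeps only $\theta=1,\eta_T$, and gives
$-p_k(Y_{-\de})-p_k(Y'_{-\de})$. This proves the proposition.
\end{proof}

\section{Main results}

\para
We now use the ordinary symbols of [L4]. A \emph{symbol} is a pair
$M=(M_+,M_-)$ of finite subsets of $\BZ_{\ge0}$. Subtracting $0,1,2,\dots$ from
the entries of the two rows, in increasing order, gives partitions
$(\al,\beta)$. We put
\[
s_M=s_{\al,\beta},\qquad D(M)=|M_+|-|M_-|,\qquad
\rk M=|\al|+|\beta|+[D(M)^2/4].
\]
Symbols with the same $(\al,\beta,D)$ are identified. A \emph{family} is a
finite multiset $Z$ in $\BZ_{\ge0}$ with multiplicities at most $2$, taken up
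to the shift $Z\mapsto\{0,0\}\cup(Z+1)$. It is called odd or even according to
the parity of $|Z|$. Let $Z_1$ be the set of its singles, that is, its entries
of multiplicity one. A symbol $M$ with entries $Z$ is given by the rows
$\de_M(z)=\pm$ of the $z\in Z_1$. All these symbols have the same rank
$\rk Z$. Let $M_0$ be the one for which the singles, in increasing order, lie
in the rows $+,-,+,\dots$. For $I\subset Z_1$ put
\[
\phi_I(M)=\prod_{z\in I}\de_M(z)\,\de_{M_0}(z).
\]

Assume that $q$ is odd, and fix $\iota$ with $\iota^2=\eta(-1)$. Let $Z$ be an
odd family, $Z'$ an even family, and $I\subset Z_1$, $I'\subset Z_1'$. Put
\begin{equation*}\tag{5.1.1}
\rho=2^{-(|Z_1|+|Z_1'|-1)/2}\sum_{M,M'}\phi_I(M)\,\phi_{I'}(M')\,
\iota^{D'/2}\,s_M(Y)\,s_{M'}(Y')\,\be_{d,d'}.
\end{equation*}
The sum is over the symbols $M,M'$ with entries $Z,Z'$ whose defects $D,D'$
satisfy $D-D'\equiv1\pmod4$, and
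\[
d=(D+D'+1)/2,\qquad d'=(D-D'+1)/2.
\]
Assume that $q$ is even. For an odd family $Z$ and $I\subset Z_1$, put
\begin{equation*}\tag{5.1.2}
\rho=2^{-(|Z_1|-1)/2}\sum_{M}\phi_I(M)\,s_M(Y)\,\be_{(D+1)/2},
\end{equation*}
where $M$ has entries $Z$ and defect $D\equiv1\pmod4$. The element $\rho$ is
unchanged when $(I,I')$, respectively $I$, is replaced by its complement, and
we count it once. Its degree is $|\rho|=\rk Z+\rk Z'$, respectively $\rk Z$.

For a family of partitions $\boldsymbol\la=(\la_\theta)_{\theta\in\Theta}$,
almost all empty, put
\[
\operatorname{sgn}\boldsymbol\la=
\prod_{\ve(\theta)=+}(-1)^{(e(\theta)-1)|\la_\theta|}
\prod_{\ve(\theta)=-}(-1)^{e(\theta)|\la_\theta|+b(\la_\theta')},
\]
where $\la'$ is the dual partition of $\la$. The following is the main result
of this paper.

\begin{thm}
Let $q$ be any prime power and $n\ge0$. The irreducible characters of
$Sp_{2n}(\Fq)$ are in bijection with the pairs $(\rho,\boldsymbol\la)$ such that
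$|\rho|+\sum_\theta e(\theta)|\la_\theta|=n$. Their values are
\[
\chi_{\rho,\boldsymbol\la}(g)=\operatorname{sgn}\boldsymbol\la\cdot
\Bigl\langle\ \rho\prod_{\theta\in\Theta}s_{\la_\theta}(Y_\theta),\ \Gamma(g)\ \Bigr\rangle
\qquad(g\in Sp_{2n}(\Fq)).
\]
Here $\Gamma(g)$ is given by {\rm(1.2.1), (2.2.1), (3.1.1)}, and the alphabets
$Y,Y',Y_\theta$ are expressed in terms of $X,X',X_o$ by {\rm(3.3.1), (3.3.2)}.
\end{thm}

\para
We give two examples, with $q$ odd. For a regular unipotent element $u$ of
$SL_2(\Fq)$ with sign $a$, we have
$\Gamma(u)=h_1(X_+)\be_1+a\sqrt q\,\be_{-1}$. Take $Z=\{0\}$, $Z'=\{0,1\}$,
$I=I'=\emptyset$. Then
\[
\rho=\tfrac12\bigl((h_1(Y'_+)+h_1(Y'_-))\,\be_{1,1}
+\iota\,\be_{1,-1}+\iota^{-1}\be_{-1,1}\bigr),
\]
which has degree $(q+1)/2$ and takes the value $(1+\iota^{-1}a\sqrt q)/2$
at $u$. Next take $Z=\{0,1,2\}$, $Z'=\emptyset$, $I=\emptyset$. Then
\[
\rho=\tfrac12\bigl(s_{(1),(1)}+s_{(1,1),\emptyset}+s_{\emptyset,(2)}\bigr)(Y)\,
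\be_{1,1}+\tfrac12\be_{-1,-1}
\]
is the unipotent character of $Sp_4(\Fq)$ of degree $q(q+1)^2/2$. At
$(u,-u')\in SL_2\times SL_2$, where $u'$ has sign $a'$, its value is
$(1+aa'q)/2$.

\para
We begin the proof. The pairs $(M,M')$ in (5.1.1) are those obtained from
$(M_0,M_0')$ by moving an even number of singles, and the $\phi_I\phi_{I'}$ are
the characters of this elementary abelian $2$-group. The map
$(D,D')\mapsto(d,d')$ is a bijection onto the pairs of odd integers, and
$n_d+n_{d'}=(D^2-1)/4+D'^2/4$. Similar remarks apply to (5.1.2). Hence by
(3.3.3) the $\rho$ form an orthonormal basis of $\CQ$, and the
$\chi_{\rho,\boldsymbol\la}$ form an orthonormal basis of $\CC$.

Multiplication by $s_\la(Y_\theta)$ is the Lusztig induction of
\[
(\theta\circ\det)\cdot\frac1{m!}\sum_{w\in S_m}\chi^\la(w)R_{T_w}(1)
\]
from $GL_m(q^e)$ or $U_m(q^e)$, where $m=|\la|$ and $e=e(\theta)$. This
function is an irreducible character in the first case, and
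$(-1)^{\binom m2+b(\la')}$ times an irreducible character in the second [LSr].
Lusztig induction multiplies the degree by a number of sign
$(-1)^{(e-1)m}$, respectively $(-1)^{em+\binom m2}$. Therefore it is enough to
prove that

\medskip\noindent
(5.4.1)\ \ each $\rho$ is a virtual character, and $\rho(1)>0$.

\para
In 5.5--5.8 we assume that $q$ is odd, and take $\iota$ as in 4.1. (Replacing
$\iota$ by $-\iota$ only permutes the $\rho$.)

Let $\CL_{i,j}$ be the span of the geometric Lusztig series attached to the
element of $SO_{2(i+j)+1}$ which has the eigenvalues $1$, $-1$ with
multiplicities $2i+1$, $2j$. We use two standard facts [DM]. First, Lusztig
induction is compatible with Lusztig series. Thus $p_k^\ve(Y)$ maps $\CL_{i,j}$
to $\CL_{i+k,j}$, $p_k^\ve(Y')$ maps it to $\CL_{i,j+k}$, and $\CQ^\perp$ is
orthogonal to all $\CL_{i,j}$. Second, an irreducible character in any other
series is, up to sign, Lusztig induced from a Levi subgroup having a general
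linear or unitary factor, on which its parameter has no eigenvalue $\pm1$.
Class functions on such a factor are uniform, so this character lies in
$\CQ^\perp$. It follows that $\CQ=\bigoplus\CL_{i,j}$. In particular the
projection on $\CQ$ preserves virtual characters.

It is convenient to work with dual symbols. Put $s^\vee_M=s_{\beta',\al'}$, and
\[
v(M,M')=\iota^{D'/2}\,s^\vee_M(Y)\,s^\vee_{M'}(Y')\,\be_{d,d'}.
\]
We say that this element has \emph{bidegree} $(\rk M,\rk M')$. We have
$s_M^\vee=s_{M^\vee}$, where $M^\vee_\pm$ is the reflection of the complement of
$M_\mp$ in a long interval $[0,N]$; see [M, I, (1.7)]. The singles of $M^\vee$
correspond to those of $M$, in the reverse order and in the same rows. So the
elements
\begin{equation*}\tag{5.5.1}
\pm2^{-(|Z_1|+|Z_1'|-1)/2}\sum_{M,M'}\phi_I(M)\,\phi_{I'}(M')\,v(M,M')
\end{equation*}
are, for varying $(Z,Z',I,I')$, exactly the $\pm\rho$. We call (5.5.1) the
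\emph{vectors of} $(Z,Z')$.

\begin{lem}
Let $Z$ be an odd and $Z'$ an even multiset as in 5.1, both nonempty. Let
$Z_0$ be obtained from $Z'$, and $Z_0'$ from $Z$, by deleting a largest entry.
Assume that the vectors of $(Z_0,Z_0')$ are virtual characters. Let $\rho$ be a
vector of $(Z,Z')$. Then there is a virtual character $f\in\CQ$, of the same
degree as $\rho$, whose component of bidegree $(\rk Z,\rk Z')$ is $\rho$.
Moreover, the defects $D$, $D'$ occurring in $f$ differ by $\pm1$ from defects
of symbols with entries $Z_0'$, $Z_0$ respectively.
\end{lem}

\begin{proof}
Let $\nu$ be the involution $f(g)\mapsto f(-g)$. It exchanges the first two
factors of $\CM$ and sends $p_T(\theta)$ to $\theta(-1)p_T(\theta)$. Recall
that $\eta_T(-1)=\ve\ka^k$ for $T=T_k^\ve$. Writing $\ol M$ for the symbol with
the rows of $M$ exchanged, and using $D'^2/4\equiv D'/2\pmod2$, we get
\begin{equation*}\tag{5.6.1}
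\nu\,v(M,M')=\ka^{\rk M'}\,v(M,\ol{M'}).
\end{equation*}
Let $\CR$ be the group of operators $A$ on $\CQ$ such that both
$\frac12(A\pm\nu A\nu)$ preserve virtual characters. It is stable under left
and right multiplication by any operator $B$ which preserves virtual
characters and satisfies $\nu B\nu=\pm B$. Examples of such $B$ are the
multiplications by
\[
p_k^+(Y),\quad p_k^+(Y'),\quad h_k[Y_++Y_-],\quad h_k[Y'_++Y'_-],
\]
and their adjoints. The last two are the Harish-Chandra inductions of $1$ and
of $\eta\circ\det$ from $GL_k$.

The functions $\frac12(\omega_a(g)\pm\omega_a(-g))$ are, up to sign, the
characters of the even and odd parts of the Weil representation. So by
Proposition 4.4 the constant term of $U^a(w)$ lies in $\CR$. The relations
\begin{align*}
U^a(w)\,p_k^+(Y)-p_k^+(Y')\,U^a(w)&=-w^{-k}U^a(w),\\
p_k^+(Y')^*\,U^a(w)-U^a(w)\,p_k^+(Y)^*&=-w^{k}U^a(w)
\end{align*}
show that all the coefficients of $U^a(w)$ lie in $\CR$. The same then holds
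for
\[
O^a(w)=U^a(w)\sum_{i,j\ge0}w^{-i-j}\,h_i[Y_++Y_-]^*\,h_j[Y'_++Y'_-]^*.
\]
The last factor adds $1/w$ to each of the four alphabets. Hence $O^a(w)$ is
obtained from $U^a(w)$ by replacing the substitution in $U_\de(w)$ by
$Y_{-\de}\mapsto Y_{-\de}+1/w$, $Y'_{-\de}\mapsto Y'_{-\de}+1/w$.

For one alphabet, the coefficient of $(-w)^m$ in $f\mapsto\Om[-wY]f[Y+1/w]$ is
the dual Bernstein operator. It adds a first column of length $m$ to $s_\la$
if $m\ge\la'_1$, and kills $s_\la$ if $m=\la_1'-1$. Applied in the alphabet
$Y_{-\de}$, it therefore adds a new largest entry to the row $\de$ of the
symbol in $s_M^\vee$.

Let $c$, $c'$ be the entries deleted from $Z$, $Z'$. Let $O^a$ be the
coefficient of $(-w)^j$ in $O^a(w)$, where $j$ is the difference of the degrees
attached to $(Z,Z')$ and $(Z_0,Z_0')$. Let $(M,M')$ have entries $(Z_0,Z_0')$.
The rank of a symbol with a given number of entries is their sum minus a
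constant, so the bidegree determines the entries which are added. Thus the
component of $O^av(M,M')$ of bidegree $(\rk Z,\rk Z')$ is
\begin{equation*}\tag{5.6.2}
\sum_{\de=\pm}a^{(1-\de)/2}\,\ka^{D(K')/2}\,v(K,K').
\end{equation*}
Here $K$ is $\ol{M'}$ with $c$ added to the row $\de$, and $K'$ is $\ol M$ with
$c'$ added to the row $\de$. A term is zero if the entry is already in that
row. To check the coefficient, note that $D(K)=\de-D'$ and $D(K')=\de-D$, which
correspond to $\be_{1-d+\de,d'}$ as required. Since
$n_{d'}\equiv(d'-1)/2\pmod 2$, the coefficient is
\[
\iota_{a,\de}\,\ka^{n_{d'}}\,\iota^{(D'-D(K'))/2}
=a^{(1-\de)/2}\,\ka^{(1-\de)/2+(d-1)/2+(d'-1)/2}
=a^{(1-\de)/2}\,\ka^{D(K')/2}.
\]
By (5.6.1), the same component of $\nu O^a\nu\,v(M,M')$ is given by (5.6.2),
up to a sign depending only on $(Z,Z')$, where now $K$ is $M'$ with $c$ added
to the row $\de$, and $K'$ is $M$ with $c'$ added to the row $-\de$.

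Let $\rho_0$ be a vector of $(Z_0,Z_0')$. Write its coefficients as
$C\phi(M,M')$, where $C$ is the power of $2$ in (5.5.1) and $\phi$ is a product
of signs of singles. We regard $\phi$ as defined for all pairs of symbols with
these entries. Exchanging the rows of both symbols multiplies $\phi$ by a
constant sign. Put $f=\frac12(O^a\pm\nu O^a\nu)\rho_0$. This is a virtual
character, and it satisfies the assertion on defects. By the above, the
coefficient of $v(K,K')$ in $f$, for $(K,K')$ with entries $(Z,Z')$, is
\begin{equation*}\tag{5.6.3}
\pm\frac C2\,\ka^{D(K')/2}\sum_{\de,\de'}
a_1^{(1-\de)/2}\,a_2^{(1-\de')/2}\,\phi(K'\setminus c',\,K\setminus c),
\end{equation*}
where $c$ is removed from a row $\de$ of $K$ containing it, and $c'$ from a row
$\de'$ of $K'$ containing it. The terms with $\de=\de'$ come from $O^a$, and the
others from $\nu O^a\nu$. The four choices of $a$ and of the sign in $f$ give
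all four pairs $(a_1,a_2)$ of signs.

If $c$ is a single of $Z$, there is one choice of $\de$, and $a_1$ decides
whether the sign of $c$ occurs in the product. If $c$ is a double, there are
two choices of $\de$, and for a suitable $a_1$ they contribute equally. The
same holds for $c'$ and $a_2$. Finally $\ka^{D(K')/2}$ is, up to sign, a product
of signs of singles. Hence, for suitable $\rho_0$, $a_1$, $a_2$, the expression
(5.6.3) is any prescribed product of signs of singles times a constant. This
constant is $\pm C/2$, multiplied by $2$ for each of $c,c'$ which is a double.
It is the constant in (5.5.1) for $(Z,Z')$. The lemma is proved.
\end{proof}

\para
We prove the following two statements by induction on $n$.

\medskip\noindent
(5.7.1)\ \ If $\be_{d,d'}$ has degree $n$, it lies in $\CL_{i,j}$, where
$(i,j)=((D^2-1)/4,\,D'^2/4)$ is its bidegree.

\noindent
(5.7.2)\ \ The vectors (5.5.1) of degree $n$ are virtual characters.
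\medskip

For $n=0$ they are clear. Let $n>0$, let $\CH$ be the span of the $\be_{d,d'}$
of degree $n$, and let $\CH'$ be its orthogonal complement in the part of
degree $n$ of $\CQ$. By induction and 5.5, each $v(M,M')\in\CH'$ lies in the
space $\CL_{i,j}$ given by its bidegree. So the orthogonal projections
$\mathrm{pr}_{i,j}$ on the $\CL_{i,j}$ preserve $\CH'$, hence also $\CH$, and on
$\CH'$ they are the projections for the bidegree.

Let $k>0$ be odd and $k'\ge0$ even, with $i=(k^2-1)/4$, $j=k'^2/4$ and
$i+j=n$. Take $Z=\{0,\dots,k-1\}$, and $Z'=\{0,\dots,k'-1\}$ if $k'>0$,
$Z'=\{0,0\}$ if $k'=0$. Then $(Z_0,Z_0')$ has degree $<n$. Let $\rho$ be a
vector of $(Z,Z')$, and let $f$ be given by Lemma 5.6. The defects in $f$
satisfy $|D|\le k$ and $|D'|\le\max(k',2)$. Under these conditions
$D^2+D'^2=k^2+k'^2$ forces $|D|=k$, $|D'|=k'$. Therefore $f$ and $\rho$ have
the same component $h$ in $\CH$, and
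\[
\mathrm{pr}_{i,j}f=(\rho-h)+\mathrm{pr}_{i,j}h.
\]
This is a virtual character. It is nonzero, because $\rho\ne h$. Its norm is
thus at least $1=\|\rho-h\|^2+\|h\|^2$, which gives $\mathrm{pr}_{i,j}h=h$. As
$\rho$ varies, the elements $h$ span the $\be_{d,d'}$ with $|D|=k$, $|D'|=k'$.
This proves (5.7.1).

Now in degrees $\le n$ the projections for the bidegree are the
$\mathrm{pr}_{i,j}$, and they preserve virtual characters. So in these degrees
Lemma 5.6 shows that the vectors of $(Z,Z')$ are virtual characters if those of
$(Z_0,Z_0')$ are. Given $(Z,Z')$ of degree $n$, shift both multisets so that
they contain $0$ and their cardinalities differ by one. Passing repeatedly from
$(Z,Z')$ to $(Z_0,Z_0')$ does not increase the degree, and leads to
$(\{0\},\emptyset)$. The vectors of this pair are $\pm\be_{1,1}$, and
$\be_{1,1}$ is the trivial character of $G_0^F$. This proves (5.7.2).

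\para
We show that $\rho(1)>0$ for $\rho$ as in (5.1.1). Only the terms with $D=1$,
$D'=0$ contribute to $\rho(1)$. Such a term gives
$\phi_I(M)\phi_{I'}(M')$ times the fake degree of the character of $W_n$
induced from $\chi_M\otimes\chi_{M'}$, where $\chi_M=\chi_{\al,\beta}$. This
fake degree is the product of those of $\chi_M$, $\chi_{M'}$ and of a Gaussian
binomial coefficient in $q^2$ which depends only on the ranks. Thus
$\rho(1)=P(q)$ for a polynomial $P$ independent of $q$. By (5.7.2), $P(q)$
divides $|G_n^F|$ for all odd $q$. Hence $P$ divides the order polynomial of
$G_n$, and it has no zero in $(1,\infty)$.

It remains to see that $P$ has a positive leading coefficient. The lowest power
of $q$ in the fake degree of $\chi_{\al,\beta}$ has exponent
$\sum(2i-2)\al_i+\sum(2i-1)\beta_i$. Among the symbols with given entries and
given defect $0$ or $1$, this is smallest for exactly one symbol, whose entries
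in decreasing order lie in the rows $+,-,+,\dots$. Tensoring with the sign
character replaces $M$ by $M^\vee$ and reverses the fake degree. So the
highest power of $q$ in $P$ comes only from $(M_0,M_0')$, where
$\phi_I\phi_{I'}=1$. This proves (5.4.1), and the theorem, for odd $q$.

\para
Finally assume that $q$ is even, and choose an odd prime power $q'$. The
unipotent characters of $Sp_{2n}(\mathbf F_{q'})$ and of $Sp_{2n}(\Fq)$ have
the same labels, and by Asai's theorem the matrices of the operators $R_T(1)$
in these bases are the same [GM, \S4.6]. Let $\jmath$ be the resulting isometry
from the span of the unipotent characters for $q'$ to that for $q$. It
commutes with the $p_k^\ve(Y)$ and their adjoints.

By 5.7, the unipotent characters for $q'$ are the elements (5.1.1) with
$Z'=\emptyset$, in which $d=d'=(D+1)/2$. The function $\jmath(\be_{d,d})$ is
killed by all the $p_T(1)^*$. As it lies in the unipotent series, it is killed
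by all the $p_T(\theta)^*$. Its degree is $d(d-1)$, which determines the odd
integer $d$. Hence $\jmath(\be_{d,d})=\zeta_d\be_d$ for some scalar $\zeta_d$.

Put $|2d-1|=2k+1$ and $Z=\{0,\dots,2k\}$. Let $\rho$ be the character (5.1.1)
for $q'$ with $Z'=I=\emptyset$. Then $(\rho,\be_{d,d})=2^{-k}$. The uniform
projection of $\rho$ is $2^{-k}\sum R_{\chi_M}$, summed over the symbols of
defect $1$ with entries $Z$, where $R_\chi=|W_n|^{-1}\sum_w\chi(w)R_{T_w}(1)$.
By [L4, 4.23], this is the uniform projection of the special character of the
family $Z$. Unipotent characters of classical groups are determined by their
uniform projections [GM, \S4.4], so $\rho$ and $\jmath(\rho)$ are the special
characters.

On the other hand, $\be_d$ is the function $\gamma_d$. Shoji's theorem
[S4, Theorem 6.2] states that, with the split element as base point, $\gamma_d$
is the cuspidal almost character of this family. Its inner product with the
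special character is $2^{-k}$. Therefore $\zeta_d=1$, and $\jmath$ sends the
elements (5.1.1) with $Z'=\emptyset$ to the elements (5.1.2). So the latter are
irreducible characters. This proves (5.4.1) for even $q$, and completes the
proof of Theorem 5.2.

\end{document}
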